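\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathcal{N}_{K/\Q}}
\newcommand{\usum}{\sideset{}{^*}\sum}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step #1:} \emph{#2.}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}

\title[Chebotarev beyond the Riemann hypothesis]
{The Chebotarev theorem beyond the range\\ of the Riemann hypothesis}
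\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q$ be a Galois extension of degree $n$ and root discriminant
$\rho$. The extended Riemann hypothesis controls the Frobenius
elements of primes larger than about $n^2$. To reach primes of size
about $n$, one has also needed Artin's holomorphy conjecture. We enter
this range with no hypothesis. Every union of conjugacy classes of
density at least $\delta$ contains the Frobenius class of a prime
\[
p\ll_{\delta,\eps}n\,\rho^{1/\delta+\eps}.
\]
Moreover, the Mertens form of the Chebotarev theorem holds for the
primes exceeding $n$ with error $O(1+\log\rho)$, uniformly over all
Galois fields. We prove a similar estimate for Artin characters of
arbitrary degree. The proofs use the Frobenius determinant with which
OpenAI excluded Landau--Siegel zeros. The main new ingredient is a
nonvanishing theorem for polynomials at algebraic integers, whose
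constant does not depend on the degree of the field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Background}

Let $K\subset\C$ be a finite Galois extension of $\Q$, with group $G$,
degree $n$, discriminant $D$, and root discriminant $\rho:=|D|^{1/n}$.
How far must one go before the Frobenius classes of the primes are
spread over $G$?

For $n=2$, the classical obstacle was a possible Landau--Siegel zero.
OpenAI~\cite{OAI} removed it by a determinant argument, which was
explained and made explicit by Banks~\cite{Ban1}, simplified by
Kerr~\cite{Ker}, and extended to a base field in~\cite{Ban2}. Since
then, Alp\"oge~\cite{Alp} has announced a formally verified proof of
the Riemann hypothesis for Dirichlet $L$-functions; see~\cite{Ban3}.
Proofs of the extended Riemann hypothesis (ERH) for all Dedekind zeta
functions have also been announced; see~\cite{Liu} and its references.

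When $n$ is large, ERH does not settle the question. Let $S\subset G$
be a union of conjugacy classes. Under ERH, the number of primes
$p\le x$ with $\Frob_p\subset S$ is
\[
\frac{|S|}{n}\operatorname{Li}(x)+O\bigl(|S|\,x^{1/2}\log(\rho x)\bigr),
\]
and for $K\ne\Q$ and $S\ne\varnothing$ the least such prime is
$O((n\log\rho)^2)$; see~\cite{LO,Ser}. Even if $S$ is half of the
group, these results say nothing about primes below $n^2$. The classical
unconditional bound for the least prime~\cite{LMO} is $\rho^{O(n)}$.

Murty, Murty, and Saradha~\cite{MMS} reduced the error term to
$O(|S|^{1/2}x^{1/2}\log(n\rho x))$ by assuming Artin's holomorphy
conjecture in addition to ERH. For sets of positive density, this
lowers the threshold from about $n^2$ to about $n$. Artin's conjecture
is not known to follow from ERH, which confines the poles of Artin
$L$-functions in the open critical strip to the critical line but does
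not remove them. For special sets $S$, one can pass to a subgroup for
which the conjecture is known. We know of no earlier result that
reaches primes of size about $n$ for arbitrary $G$ and arbitrary $S$
of positive density.

\subsection{Results}

Our results are unconditional, and their proofs use none of the recent
work on the Riemann hypothesis. An asterisk on a sum restricts it to
the primes that are unramified in $K$, and we put
\[
\cL:=\log\rho+20.
\]

\begin{theorem}\label{thm:least}
Let $\delta\in(0,1]$ and $\eps>0$. There is an effectively computable
constant $C(\delta,\eps)$ with the following property. For every finite
Galois extension $K/\Q$ and every union $S\subset G$ of conjugacy
classes with $|S|\ge\delta n$, there is an unramified prime $p$ with
\[
\Frob_p\subset S\qquad\text{and}\qquad
p\le C(\delta,\eps)\,n\,\rho^{1/\delta+\eps}.
\]
\end{theorem}

For fields of bounded root discriminant, this bound is $O(n)$, whereas
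ERH gives $O(n^2)$. For another example, let $K$ be the $\ell$-division
field of a fixed abelian variety of dimension $d$ over $\Q$, where
$\ell$ is a large prime. Then $\rho\ll\ell$, by Fontaine's bound~\cite{Fon}
at $\ell$ and the semistable reduction theorem at the other primes. In
the generic case $n\asymp\ell^{e}$ with $e=2d^2+d+1$, and
Theorem~\ref{thm:least} replaces the exponent $2e+\eps$ given by ERH
with $e+1/\delta+\eps$. (In this example the implied constants depend
on the abelian variety.)

The primes in this range also occur with the expected frequency.

\begin{theorem}\label{thm:sets}
For every finite Galois extension $K/\Q$, every union $S\subset G$ of
conjugacy classes, and all $x\ge n$,
\[
\Biggl|\ \usum_{\substack{n<p\le x\\ \Frob_p\subset S}}\frac{\log p}{p}
-\frac{|S|}{n}\log\frac{x}{n}\Biggr|\le 500\,\cL .
\]
\end{theorem}

Thus, in any family of fields with $n\to\infty$ and $\rho=n^{o(1)}$,
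the Frobenius classes of the primes in $(n,n^{1+\eps}]$, weighted by
$(\log p)/p$, become equidistributed in total variation.

For a single character, the lower limit $n$ is not needed.

\begin{theorem}\label{thm:char}
For every finite Galois extension $K/\Q$, every nontrivial irreducible
character $\chi$ of $G$, and all $x\ge1$,
\[
\Biggl|\ \usum_{p\le x}\frac{\chi(\Frob_p)\log p}{p}\Biggr|
\le 200\,\chi(1)\,\cL .
\]
\end{theorem}

\begin{corollary}\label{cor:L}
With $\chi$ as in Theorem~\ref{thm:char}, the Artin $L$-function satisfies
\[
\bigl|\log|L(1,\chi)|\bigr|\le\chi(1)\bigl(\log\cL+O(1)\bigr).
\]
\end{corollary}

\begin{proof}[Proof of the corollary from Theorem~\ref{thm:char}]
Let $s>1$ and $z:=e^{\cL}$. The Euler factors at the primes $p\le z$
contribute at most $\chi(1)(\log\cL+O(1))$ to $|\log L(s,\chi)|$. The
ramified primes $p>z$ contribute $O(\chi(1))$ by \eqref{eq:ram} below,
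and so do the proper prime powers. Partial summation against the
decreasing weight $p^{1-s}/\log p$ bounds the remaining terms by
$400\chi(1)\cL/\log z=400\chi(1)$. Now let $s\to1$.
\end{proof}

These results fall short of Artin's conjecture, which we do not prove.
They give its range of primes but not its error term, since the errors
in Theorems~\ref{thm:sets} and~\ref{thm:char} do not tend to zero.
They improve on ERH only when $\rho$ is at most a suitable power of
$n$, and they are of no use for very sparse sets $S$.

\subsection{Outline of the proof}

We attach a variable $x_g$ to each $g\in G$, and we evaluate
polynomials at the points $(g\theta)_{g\in G}$ with $\theta\in\cO_K$.

\medskip\noindent\emph{Nonvanishing.}
Suppose that a nonzero polynomial has degree about $a_g$ in $x_g$.
Proposition~\ref{prop:zero} finds a point $\theta$ at which it does not
vanish, whose size is at most $22\rho$ times the \emph{geometric mean}
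of the numbers $a_g$. The convexity argument of~\cite{OAI,Ban1} dilates
a box by the rank of the lattice. In rank $n$, that would cost an error
$\log n$, which is the whole length of the range from $n$ to $n^2$. We
use Poisson summation with a Gaussian weight instead.

\medskip\noindent\emph{The determinant.}
Given $X\subset T\subset G$, we take monomials of degree about
$H\kappa$ in each variable from $X$, about $\kappa$ in each variable
from $T\setminus X$, and zero in the others. We fix the monomials first
and then choose the points, so that the mean exponents are known
exactly. This gives a nonzero determinant $\Delta\in\cO_K$.

\medskip\noindent\emph{The two bounds.}
If $\phi$ is the Frobenius element at a prime ideal $\mathfrak p$ above
$p$, then $x_g^p-x_{\phi g}$ vanishes modulo $\mathfrak p$ at all of our
points. Each $g\in T$ with $\phi g\in T$ therefore contributes a power
of $\mathfrak p$ to $\Delta$. Comparing with the size of $\Nm(\Delta)$,
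we find that Frobenius elements cannot carry $X$ into $T$ much more
often than random elements do (Corollary~\ref{cor:main}).

\medskip\noindent\emph{The choice of sets.}
The choice $X=\{1\}$ and $H\asymp n$ gives Theorem~\ref{thm:least}.
Arbitrary sets $X$ with $H=8$ give a discrepancy bound for all pairs of
subsets of $G$, once the diagonal terms have been made negligible by
passing to a class field tower. Grothendieck's inequality turns this
bound into Theorem~\ref{thm:char}. The two choices together give
Theorem~\ref{thm:sets}.

\medskip
The use of unequal degrees, and the extraction of prime powers by row
operations, are due to OpenAI~\cite{OAI}; we learned them
from~\cite{Ban1}. Comparing Gaussian sums with integrals through the
dual lattice goes back at least to Banaszczyk~\cite{Bnz}, and it was
used for fields of small root discriminant by Peikert and
Rosen~\cite{PR}. The passage from discrepancy to eigenvalues by
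Grothendieck's inequality is an idea of Conlon and Zhao~\cite{CZ}.

\subsection{Conventions}

We reserve $p$ for primes, and we interpret $0^0$ as $1$. Implied
constants are absolute unless a dependence is indicated. For
$\theta\in K$ we put
\[
\|\theta\|:=\Bigl(\frac1n\sum_{g\in G}|g\theta|^2\Bigr)^{1/2}.
\]
When $K$ is replaced by a larger field $K'$, the corresponding objects
are denoted by $G'$, $n'$, $\rho'$, and so on.

\subsection{The Frobenius measures}

For an unramified prime $p$, let $\nu_p$ be the uniform probability
measure on the conjugacy class $\Frob_p$. For $1\le y\le x$ and any
subset $B\subset G$, define
\[
\cD_{y,x}(B):=\usum_{y<p\le x}\Bigl(\nu_p(B)-\frac{|B|}{n}\Bigr)
\frac{\log p}{p}.
\]
This is additive in $B$, and $\cD_{y,x}(G)=0$. If $K'\supset K$ is
Galois over $\Q$ and unramified at $p$, then $\nu_p$ is the image of
$\nu'_p$ under the restriction map $G'\to G$.

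\subsection{Dependency diagram}

The arrows below record the order of deduction.
\[
\begin{tikzcd}[column sep=small,row sep=small]
\text{Lemma \ref{lem:deriv}}\arrow[r]
&\text{Lemma \ref{lem:decay}}\arrow[r]
&\text{Proposition \ref{prop:zero}}\arrow[d]\\
\text{Lemma \ref{lem:moments}}\arrow[r]
&\text{Lemmas \ref{lem:arch} and \ref{lem:padic}}\arrow[d]
&\text{Lemma \ref{lem:points}}\arrow[l]\\
\text{Theorem \ref{thm:least}}
&\text{Corollary \ref{cor:main}}\arrow[l]\arrow[r]\arrow[d]
&\text{Lemma \ref{lem:cut}}\arrow[d]\arrow[dl]\\
&\text{Theorem \ref{thm:sets}}
&\text{Theorem \ref{thm:char}}\arrow[l]
\end{tikzcd}
\]

\section{Classical input}

We use the bounds of Chebyshev and Mertens (see~\cite{RS}) in the form
\[
\sum_{p\le x}\log p\le2x,\qquad
\Bigl|\sum_{p\le x}\frac{\log p}{p}-\log x\Bigr|\le2\qquad(x\ge1).
\]
If $p$ has ramification index $e\ge2$ in the Galois field $K$, then
$p^{n(1-1/e)}$ divides $D$. Hence
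\begin{equation}\label{eq:ram}
\sum_{p\mid D}\log p\le2\log\rho,
\end{equation}
and for $1\le y\le x$ it follows that
\begin{equation}\label{eq:mertens}
\log\frac xy-4-\frac{2\log\rho}{\max\{2,y\}}
\le\usum_{y<p\le x}\frac{\log p}{p}\le\log\frac xy+4.
\end{equation}

We also need three standard facts.
\begin{itemize}
\item[(F1)] The root discriminant of a compositum of two number fields
is at most the product of their root discriminants.
\item[(F2)] The Hilbert class field tower of $\Q(\sqrt{-30030})$ is
infinite (Golod and Shafarevich; see~\cite{Roq}). Its fields are totally
complex, Galois over $\Q$, and unramified at every $p>13$. They all have
root discriminant $\sqrt{120120}<e^6$.
\item[(F3)] (Grothendieck's inequality; see~\cite{Kri} for the constant.)
Let $(c_{gh})$ be a finite real matrix, and let $u_g,v_h$ be unit vectors
in a real Hilbert space. Then
\[
\sum_{g,h}c_{gh}\langle u_g,v_h\rangle
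\le2\max_{s_g,t_h\in\{\pm1\}}\sum_{g,h}c_{gh}\,s_gt_h.
\]
\end{itemize}

\section{The nonvanishing proposition}

We first prove two facts about polynomials in Gaussian space. Let
$n=2m\ge2$, and fix real numbers $a_j\ge b_j\ge1$ for $1\le j\le m$. On
$\C^m$ we give the monomial $\prod_jz_j^{\alpha_j}\bar z_j^{\beta_j}$ the
\emph{weight} $\sum_j(\alpha_j/a_j+\beta_j/b_j)$. Let $\cP_t$ be the
span of the monomials of weight at most $t$. We use the inner product
\[
\langle Q_1,Q_2\rangle:=\pi^{-m}\int_{\C^m}Q_1\overline{Q_2}\,
e^{-|z|^2}\,dz,
\]
where $dz$ is Lebesgue measure, and we write $\|Q\|_2$ for the norm. Put
$\partial_j:=\partial/\partial z_j$ and
$\bar\partial_j:=\partial/\partial\bar z_j$. Integration by parts gives
the adjoints
\[
\partial_j^*=z_j-\bar\partial_j,\qquad
\bar\partial_j^*=\bar z_j-\partial_j,
\]
on smooth functions all of whose derivatives have polynomial growth.

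\begin{lemma}[Derivatives]\label{lem:deriv}
For every $Q\in\cP_t$,
\[
\sum_{j=1}^m\Bigl(\frac{\|\partial_jQ\|_2^2}{a_j}
+\frac{\|\bar\partial_jQ\|_2^2}{b_j}\Bigr)\le t\,\|Q\|_2^2.
\]
\end{lemma}

\begin{proof}
The left side is $\langle\Lambda Q,Q\rangle$, where
$\Lambda:=\sum_j(\partial_j^*\partial_j/a_j
+\bar\partial_j^*\bar\partial_j/b_j)$. The operator $\Lambda$ multiplies
a monomial by its weight and adds monomials of smaller weight. It is
therefore a self-adjoint operator on the finite-dimensional space
$\cP_t$ whose eigenvalues lie in $[0,t]$.
\end{proof}

For $\xi\in\C^m$, put
\[
e_\xi(z):=\exp\Bigl(i\sum_j(\xi_jz_j+\bar\xi_j\bar z_j)\Bigr),
\qquad q(\xi):=\sum_j\frac{|\xi_j|^2}{b_j}.
\]
It is important that $q$ involves only the smaller number $b_j$ of each
pair.

\begin{lemma}[Fourier decay]\label{lem:decay}
For every $Q\in\cP_{n+1}$ and every $\xi\ne0$,
\[
|\langle e_\xi Q,Q\rangle|\le\Bigl(\frac{16n}{q(\xi)}\Bigr)^{n}\|Q\|_2^2.
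\]
\end{lemma}

\begin{proof}
Write $q=q(\xi)$, and put
\[
E:=-i\sum_j\frac{\xi_j}{b_j}\,\bar\partial_j,\qquad J:=E+E^*.
\]
Let $F\in\cP_t$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:deriv}, we have $\|EF\|_2\le\sqrt{qt}\,\|F\|_2$. Since
$b_j\ge1$, the polynomial $E^*F$ lies in $\cP_{t+1}$, and so
\[
\|E^*F\|_2^2=\langle F,EE^*F\rangle
\le\sqrt{q(t+1)}\,\|F\|_2\|E^*F\|_2.
\]
Thus $J$ maps $\cP_t$ to $\cP_{t+1}$ with norm at most $2\sqrt{q(t+1)}$.
As $3n+1\le4n$, we deduce that
\begin{equation}\label{eq:Jpower}
\|J^lQ\|_2\le(4\sqrt{qn}\,)^l\,\|Q\|_2\qquad(0\le l\le2n).
\end{equation}

Regard $e_\xi$ as a multiplication operator. Its commutators are
$[\bar\partial_j,e_\xi]=i\bar\xi_je_\xi$ and
$[\bar\partial_j^*,e_\xi]=-i\xi_je_\xi$, so that $[J,e_\xi]=2q\,e_\xi$.
Taking this commutator $2n$ times and using the symmetry of $J$, we get
\[
(2q)^{2n}\langle e_\xi Q,Q\rangle
=\sum_{l=0}^{2n}(-1)^l\binom{2n}{l}\langle e_\xi J^lQ,J^{2n-l}Q\rangle.
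\]
Since $|e_\xi|=1$, the right side has absolute value at most
$(8\sqrt{qn}\,)^{2n}\|Q\|_2^2$ by \eqref{eq:Jpower}. The lemma follows.
\end{proof}

\begin{proposition}[Nonvanishing]\label{prop:zero}
Assume that $K$ is totally complex. Let $a_g\ge1$ $(g\in G)$ be real
numbers with geometric mean $\mathbf a$. Let $P\in\C[x_g:g\in G]$ be a
nonzero polynomial, each of whose monomials $\prod_gx_g^{\alpha_g}$
satisfies $\sum_g\alpha_g/a_g\le n$. Then there is $\theta\in\cO_K$ with
\[
P\bigl((g\theta)_{g\in G}\bigr)\ne0\qquad\text{and}\qquad
\|\theta\|\le22\,\rho\,\mathbf a.
\]
\end{proposition}

\begin{proof}
Let $c\in G$ be complex conjugation, and write
$G=\{g_1,cg_1,\ldots,g_m,cg_m\}$ with $a_{g_j}\ge a_{cg_j}$. We apply the
preceding lemmas with $a_j:=a_{g_j}$ and $b_j:=a_{cg_j}$. Put
$r:=5\rho\mathbf a$, and embed $\cO_K$ as a lattice in $\C^m$ by
\[
z_j(\theta):=\frac{\sqrt{a_j}}{r}\,g_j\theta.
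\]
Then $P((g\theta)_g)=Q(z(\theta))$ for a nonzero polynomial $Q\in\cP_n$.

\step{1}{the dual lattice has no short vectors}
Let $\mathfrak d^{-1}$ be the inverse different, which is dual to
$\cO_K$ under the trace form. For $\omega\in\mathfrak d^{-1}$ we have
\[
e^{2\pi i\Tr(\omega\theta)}=e_{\xi(\omega)}(z(\theta)),
\qquad\text{where}\quad
\xi_j(\omega):=\frac{2\pi r}{\sqrt{a_j}}\,g_j\omega.
\]
If $\omega\ne0$, then $\prod_j|g_j\omega|^2=|\Nm(\omega)|\ge\rho^{-n}$.
The inequality of the arithmetic and geometric means now gives
\[
q(\xi(\omega))=4\pi^2r^2\sum_j\frac{|g_j\omega|^2}{a_jb_j}
\ge\frac{4\pi^2r^2m}{(\rho\mathbf a)^2}=50\pi^2n>320n.
\]

\step{2}{sums are comparable to integrals}
The function $\sqrt q$ is a Euclidean norm on a real space of dimension
$n$. By Step~1, distinct points $\xi(\omega)$ are at distance more than
$r_0:=\sqrt{320n}$ in this norm. Comparing volumes, we see that at most
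$(2l+3)^n$ of them satisfy $lr_0\le\sqrt q<(l+1)r_0$. Hence
\[
\sum_{\omega\ne0}\Bigl(\frac{16n}{q(\xi(\omega))}\Bigr)^n
\le\sum_{l\ge1}\Bigl(\frac{2l+3}{20l^2}\Bigr)^n
\le\sum_{l\ge1}\frac{1}{(4l)^2}<\frac12.
\]
Let $F\in\cP_{n+1}$. By Poisson summation,
\[
\sum_{\theta\in\cO_K}|F(z(\theta))|^2e^{-|z(\theta)|^2}
=c_0\sum_{\omega\in\mathfrak d^{-1}}\langle e_{\xi(\omega)}F,F\rangle,
\]
where $c_0>0$ does not depend on $F$. We apply Lemma~\ref{lem:decay} to
the terms with $\omega\ne0$ and obtain
\begin{equation}\label{eq:sample}
\frac{c_0}{2}\,\|F\|_2^2
\le\sum_{\theta\in\cO_K}|F(z(\theta))|^2e^{-|z(\theta)|^2}
\le\frac{3c_0}{2}\,\|F\|_2^2.
\end{equation}

\step{3}{a small point}
We have $z_jQ=\partial_j^*Q+\bar\partial_jQ$ and
$\|\partial_j^*Q\|_2^2=\|\partial_jQ\|_2^2+\|Q\|_2^2$. Since
$a_j\ge b_j\ge1$, Lemma~\ref{lem:deriv} yields
\[
\sum_j\frac{\|z_jQ\|_2^2}{a_j}\le2(n+m)\|Q\|_2^2=3n\|Q\|_2^2.
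\]
Give each $\theta\in\cO_K$ the mass
$|Q(z(\theta))|^2e^{-|z(\theta)|^2}$. Apply the lower bound in
\eqref{eq:sample} to $Q$, and the upper bound to each
$z_jQ\in\cP_{n+1}$. This shows that the total mass is positive, and that
the mean of $\sum_j|z_j(\theta)|^2/a_j$ with respect to it is at most
$9n$. Therefore some $\theta$ with $Q(z(\theta))\ne0$ satisfies
\[
\|\theta\|^2=\frac{2r^2}{n}\sum_j\frac{|z_j(\theta)|^2}{a_j}
\le18r^2=450\,\rho^2\mathbf a^2<(22\,\rho\,\mathbf a)^2.\qedhere
\]
\end{proof}

\section{The monomials, the points, and the determinant}
\label{sec:det}

In \S\S\ref{sec:det}--\ref{sec:padic}, the field $K$ is totally complex.

\subsection{The monomials}

Fix sets $\varnothing\ne X\subset T\subset G$ and integers
$H,\kappa\ge1$. Put $Y:=T\setminus X$ and $k:=|T|$, and let
\[
h_g:=\begin{cases}H&\text{if $g\in X$,}\\ 1&\text{if $g\in Y$,}\end{cases}
\qquad W:=\kappa\sum_{g\in T}h_g.
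\]
Our set of exponents is
\[
\cA:=\Bigl\{\alpha\in\Z_{\ge0}^{T}:
\sum_{g\in T}\lfloor\alpha_g/h_g\rfloor\le k\kappa\Bigr\},
\qquad N:=|\cA|.
\]
Let $\mu_g$ be the mean of $\alpha_g$ over $\cA$, and put
$\mu:=\sum_{g\in T}\mu_g$.

\begin{lemma}[Moments]\label{lem:moments}
We have $\mu_g=\mu_X$ for $g\in X$ and $\mu_g=\mu_Y$ for $g\in Y$, where
\[
\mu_Y:=\frac{k\kappa}{k+1},\qquad\mu_X:=H\mu_Y+\frac{H-1}{2}.
\]
The mean of $\alpha_g^2$ over $\cA$ is at most $6\kappa^2h_g^2$. Moreover,
\begin{equation}\label{eq:mu}
\log N\le2W,\quad W\le2\mu,\quad\mu_Y\le\frac{\mu_X}{H},\quad
\mu\le\mu_X\Bigl(|X|+\frac{|Y|}{H}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha_g=h_g\beta_g+r_g$ with $0\le r_g<h_g$. As $\alpha$ runs over
$\cA$, the remainders vary freely, and $\beta$ runs over the nonnegative
integer vectors with $\sum_g\beta_g\le k\kappa$. Comparing coefficients of
$t^{k\kappa}$ in $t^j(1-t)^{-k-j-1}$ gives
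\[
\sum_\beta\binom{\beta_g}{j}=\binom{k\kappa+k}{k+j}\qquad(j\ge0).
\]
Thus $\beta_g$ has mean $k\kappa/(k+1)$, which gives the formulas for
$\mu_g$, and $\binom{\beta_g}{2}$ has mean at most $\kappa^2$. It follows
that $(\beta_g+1)^2$ has mean at most $2\kappa^2+3\kappa+1\le6\kappa^2$.
Since $\alpha_g<h_g(\beta_g+1)$, this bounds the mean of $\alpha_g^2$. Next,
\[
N=H^{|X|}\binom{k\kappa+k}{k}\le e^{(H-1)|X|}\,4^{k\kappa}\le e^{2W}.
\]
The remaining inequalities follow from the formulas for $\mu_X$ and
$\mu_Y$, since $\mu_Y\ge\kappa/2$.
\end{proof}

\subsection{The points}

Put
\[
R:=44\,\rho\,\kappa^{k/n}H^{|X|/n}.
\]

\begin{lemma}\label{lem:points}
There are $\theta_1,\ldots,\theta_N\in\cO_K$ with $\|\theta_i\|\le R$ such
that
\[
\Delta:=\det\Bigl(\prod_{g\in T}(g\theta_i)^{\alpha_g}\Bigr)_{\alpha\in\cA,\
1\le i\le N}
\]
is a nonzero element of $\cO_K$.
\end{lemma}

\begin{proof}
Let $a_g:=2\kappa h_g$ for $g\in T$, and $a_g:=1$ for $g\notin T$. Then
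$22\rho\mathbf a\le R$, and every $\alpha\in\cA$ satisfies
\[
\sum_{g\in T}\frac{\alpha_g}{a_g}
\le\frac{1}{2\kappa}\sum_{g\in T}\bigl(\lfloor\alpha_g/h_g\rfloor+1\bigr)
\le k\le n.
\]
By Proposition~\ref{prop:zero}, the $N$ monomials with exponents in $\cA$
are linearly independent as functions on
$\{\theta\in\cO_K:\|\theta\|\le R\}$. Their matrix of values therefore
has a nonzero minor of order $N$.
\end{proof}

\section{The Archimedean bound}

A single conjugate of $\theta_i$ may be as large as a constant times
$R\sqrt n$. To avoid losing this factor, we separate the contribution of
each row from that of each column, and only then average over the
conjugates of $\Delta$.

\begin{lemma}\label{lem:arch}
We have
\[
\frac{\log|\Nm(\Delta)|}{nN}\le\mu\log R+9W.
\]
\end{lemma}

\begin{proof}
For $t\ge0$ and $u>0$ we have $t\log u\le2t\sqrt u\le t^2+u$. Taking
$t=\alpha_g/(\kappa h_g)$, we get
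\[
u^{\alpha_g}\le\exp\Bigl(\frac{\alpha_g^2}{\kappa h_g}+\kappa h_gu\Bigr),
\]
which also holds for $u=0$. Let $\sigma\in G$, and apply this bound with
$u=|\sigma g\theta_i|/R$. The entry in position $(\alpha,i)$ of the matrix
defining $\sigma(\Delta)$ has absolute value at most
\[
\prod_{g\in T}R^{\alpha_g}\exp\Bigl(\frac{\alpha_g^2}{\kappa h_g}\Bigr)
\cdot\prod_{g\in T}\exp\Bigl(\frac{\kappa h_g|\sigma g\theta_i|}{R}\Bigr).
\]
The first product depends only on the row, and the second only on the
column. Expanding the determinant into its $N!\le N^N$ terms and using
Lemma~\ref{lem:moments}, we find that
\[
\frac{\log|\sigma(\Delta)|}{N}\le\log N+\mu\log R+6W
+\frac1N\sum_{i=1}^N\sum_{g\in T}\frac{\kappa h_g|\sigma g\theta_i|}{R}.
\]
The mean of $|\sigma g\theta_i|$ over $\sigma\in G$ is at most
$\|\theta_i\|\le R$, so the last term has mean at most $W$. Since
$\log N\le2W$, the lemma follows.
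\end{proof}

\section{The $p$-adic bound}
\label{sec:padic}

\begin{lemma}\label{lem:padic}
We have
\[
\frac{\log|\Nm(\Delta)|}{nN}\ge
\sum_{g\in T}\mu_g\usum_{h_g<p\le\kappa h_g}\nu_p(Tg^{-1})\frac{\log p}{p}-2W.
\]
\end{lemma}

\begin{proof}
Let $p$ be unramified, let $\mathfrak p$ be a prime ideal of $\cO_K$ above
$p$, and let $\phi\in G$ be its Frobenius element. Put
\[
U:=\{g\in T:\phi g\in T,\ h_g<p\}.
\]
For $\alpha\in\cA$, let $l_g:=\lfloor\alpha_g/p\rfloor$ and define
\[
P_\alpha:=\prod_{g\in T\setminus U}x_g^{\alpha_g}\
\prod_{g\in U}x_g^{\alpha_g-pl_g}\bigl(x_g^p-x_{\phi g}\bigr)^{l_g}.
\]

\step{1}{the change of basis is unimodular}
The exponents that occur in $P_\alpha$ arise as follows. We choose integers
$0\le j_g\le l_g$ for $g\in U$, subtract $pj_g$ from the coordinate $g$ of
$\alpha$, and then add $j_g$ to the coordinate $\phi g$. As $p>h_g$, the
subtractions lower $\sum_g\lfloor\alpha_g/h_g\rfloor$ by at least
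$\sum_gj_g$. The additions raise it by at most the same amount. Hence all
of these exponents lie in $\cA$. Unless every $j_g$ is zero, the total
degree has decreased. If we order $\cA$ by total degree, the matrix
expressing the polynomials $P_\alpha$ in terms of the monomials is
therefore triangular, with ones on the diagonal. Consequently,
\[
\Delta=\det\Bigl(P_\alpha\bigl((g\theta_i)_{g\in T}\bigr)\Bigr)_{\alpha,i}.
\]

\step{2}{divisibility}
For every $\theta\in\cO_K$ we have
$(g\theta)^p\equiv\phi g\theta\bmod\mathfrak p$. Thus the row $\alpha$ of the
new matrix is divisible by $\mathfrak p^{\sum_{g\in U}l_g}$, and
\[
\operatorname{ord}_{\mathfrak p}(\Delta)\ge
\sum_{g\in U}\sum_{\alpha\in\cA}\lfloor\alpha_g/p\rfloor.
\]

\step{3}{summing over the primes}
The number $\operatorname{ord}_p(\Nm(\Delta))/n$ is the mean of
$\operatorname{ord}_{\mathfrak p}(\Delta)$ over the prime ideals above $p$.
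For a given $g$, the proportion of these ideals for which $\phi g\in T$ is
$\nu_p(Tg^{-1})$. Hence
\[
\frac{\operatorname{ord}_p(\Nm(\Delta))}{nN}\ge
\sum_{\substack{g\in T\\ h_g<p}}\nu_p(Tg^{-1})\cdot
\frac1N\sum_{\alpha\in\cA}\lfloor\alpha_g/p\rfloor.
\]
Multiply by $\log p$ and sum over the unramified primes. All terms are
nonnegative, so for each $g$ we may discard those with $p>\kappa h_g$. In
the remaining terms, the mean of $\lfloor\alpha_g/p\rfloor$ is at least
$\mu_g/p-1$. Since $\Nm(\Delta)$ is a nonzero integer and
$\sum_{p\le\kappa h_g}\log p\le2\kappa h_g$, the lemma follows.
\end{proof}

\begin{corollary}[The main inequality]\label{cor:main}
With the notation of \S\ref{sec:det},
\begin{multline}\label{eq:raw}
\sum_{g\in T}\mu_g\usum_{h_g<p\le\kappa h_g}\nu_p(Tg^{-1})\frac{\log p}{p}\\
\le\mu\Bigl(\frac{|T|}{n}\log\kappa+\frac{|X|}{n}\log H+\log\rho+26\Bigr),
\end{multline}
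and
\begin{multline}\label{eq:main}
\mu_X\sum_{g\in X}\cD_{H,\kappa H}(Tg^{-1})
+\mu_Y\sum_{g\in Y}\cD_{1,\kappa}(Tg^{-1})\\
\le\mu\Bigl(2\cL-10+\frac{|X|}{n}\log H\Bigr).
\end{multline}
\end{corollary}

\begin{proof}
By Lemmas~\ref{lem:arch} and~\ref{lem:padic}, the left side of
\eqref{eq:raw} is at most $\mu\log R+11W$. This gives \eqref{eq:raw},
because $W\le2\mu$ and $\log44+22<26$. By \eqref{eq:mertens}, for each
$g\in T$ we have
\[
\frac{|T|}{n}\usum_{h_g<p\le\kappa h_g}\frac{\log p}{p}
\ge\frac{|T|}{n}\log\kappa-4-\log\rho.
\]
Multiplying by $\mu_g$, summing over $g$, and subtracting the result from
\eqref{eq:raw}, we obtain \eqref{eq:main}.
\end{proof}

\section{Conclusion of the proofs}

From now on, $K$ is an arbitrary finite Galois extension of $\Q$.

\begin{proof}[Proof of Theorem~\ref{thm:least}]
Choose $\eta\in(0,\delta/4)$ so small that
\[
\frac{1+2\eta}{\delta-2\eta}\le\frac1\delta+\eps,
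\]
and fix a prime $\ell>1+1/\eta$. The field $K':=K(e^{2\pi i/\ell})$ is
totally complex, with $1/\eta\le n'\le\ell n$, and $\rho'\le\ell\rho$ by
(F1). Let $S'\subset G'$ be the preimage of $S$. We apply \eqref{eq:raw}
to $K'$ with
\[
X:=\{1\},\qquad T:=\{1\}\cup(G'\setminus S'),\qquad H:=\ell n'.
\]
Then $|T|/n'\le1-\delta+\eta$, and $\mu\le(1+\eta)\mu_X$ by \eqref{eq:mu}.
Also, $2/H\le\eta$ and $(\log H)/n'\le\log\ell+1$.

Let $\kappa\ge1$ be an integer, and suppose that no prime $p\le\kappa H$
unramified in $K$ has $\Frob_p\subset S$. Then $\nu'_p(T)=1$ for every
$p\le\kappa H$ unramified in $K'$. In \eqref{eq:raw} we keep only the term
$g=1$, divide by $\mu_X$, and use \eqref{eq:mertens}. This gives
\[
\log\kappa-4-\eta\log\rho'
\le(1+\eta)\bigl((1-\delta+\eta)\log\kappa+\log\rho'+\log\ell+27\bigr).
\]
Since $(1+\eta)(1-\delta+\eta)\le1-\delta+2\eta$, it follows that
\[
(\delta-2\eta)\log\kappa\le(1+2\eta)\log\rho+O_\ell(1).
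\]
Thus $\kappa\le C_1\rho^{1/\delta+\eps}$ for an effectively computable
$C_1=C_1(\delta,\eps)$. The supposition therefore fails for
$\kappa:=\lfloor C_1\rho^{1/\delta+\eps}\rfloor+1$, and we obtain a prime of
the required kind with $p\le\kappa H\le\ell^2n\kappa$.
\end{proof}

For the other two theorems, we need to control the terms with $g\in Y$ in
\eqref{eq:main}. For $A,B\subset G$ and $x\ge1$, define
\[
\cE_x(A,B):=\frac1n\sum_{g\in A}\cD_{1,x}(Bg^{-1})
=\frac1n\sum_{g\in A}\sum_{h\in B}\cD_{1,x}(\{hg^{-1}\}).
\]
This is additive in each set, and
\begin{equation}\label{eq:zerosum}
\cE_x(A,G)=\cE_x(G,B)=0.
\end{equation}

\begin{lemma}[Discrepancy for pairs of sets]\label{lem:cut}
For all $A,B\subset G$ and all $x\ge1$, we have $|\cE_x(A,B)|\le25\cL$.
\end{lemma}

\begin{proof}
We may assume that $x$ is an integer. Let $M$ be the maximum of
$|\cE_x(A,B)|$ over all pairs $A,B\subset G$. In the first two steps, we
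assume that $K$ is totally complex.

\step{1}{nested and disjoint pairs}
Let $\varnothing\ne X\subset T\subset G$, and apply \eqref{eq:main} with
$H:=8$ and $\kappa:=x$. By \eqref{eq:mu}, we have $\mu\le n\mu_X$ and
$\mu_Y\le\mu_X/8$. The sum over $Y$ equals $n\,\cE_x(Y,T)$, which is at
least $-nM$. Furthermore,
\[
\cD_{8,8x}-\cD_{1,x}=\cD_{x,8x}-\cD_{1,8},
\]
and by \eqref{eq:mertens} the right side has absolute value at most
$2(\log8+4)$ on every set. Dividing \eqref{eq:main} by $n\mu_X$, and noting
that $3\log8-2<5$, we obtain
\[
\cE_x(X,T)\le\gamma,\qquad\text{where}\quad\gamma:=\frac M8+2\cL+5.
\]
This is trivially true for $X=\varnothing$ as well. If $A$ and $B$ are
disjoint, then $A\subset G\setminus B$, and \eqref{eq:zerosum} gives
$\cE_x(A,B)=-\cE_x(A,G\setminus B)\ge-\gamma$.

\step{2}{arbitrary pairs}
Let $Z$ be a uniformly random subset of $G$. For any $A,B\subset G$, the
sets $A\cap Z$ and $B\setminus Z$ are disjoint, and the expected value of
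$\cE_x(A\cap Z,B\setminus Z)$ is
\[
\frac14\Bigl(\cE_x(A,B)-\frac{|A\cap B|}{n}\,\cD_{1,x}(\{1\})\Bigr).
\]
Since $\nu_p(\{1\})\ge0$, we have $\cD_{1,x}(\{1\})\ge-(\log x+4)/n$. By
Step~1,
\[
\cE_x(A,B)\ge-4\gamma-\frac{\log x+4}{n}.
\]
Replacing $B$ by its complement gives the matching upper bound. Hence
$M\le4\gamma+(\log x+4)/n$, that is,
\begin{equation}\label{eq:M}
M\le16\cL+40+\frac{2(\log x+4)}{n}.
\end{equation}

\step{3}{passing to a tower}
Now let $K$ be arbitrary, and let $K'$ be its compositum with a field from
the tower in (F2). Then $K'$ is totally complex and Galois over $\Q$, and
$\cL'\le\cL+6$ by (F1). If $A',B'\subset G'$ are the preimages of $A,B$,
then every prime unramified in $K'$ contributes equally to $\cE_x(A,B)$ and
to $\cE'_x(A',B')$. The primes that ramify in $K'$ but not in $K$
contribute at most $\sum_{p\le13}(\log p)/p<2$ in absolute value. Thus
$M\le M'+2$. We apply \eqref{eq:M} to $K'$ and let $n'\to\infty$ with $x$
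fixed. As $\cL\ge20$, this gives
\[
M\le16(\cL+6)+42\le25\cL.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Let $\psi$ be a unitary representation of $G$ with character $\chi$, and put
\[
\lambda:=\usum_{p\le x}\frac{\chi(\Frob_p)}{\chi(1)}\cdot\frac{\log p}{p},
\qquad c_{gh}:=\frac1n\,\cD_{1,x}(\{hg^{-1}\}).
\]
By Schur's lemma, and since $\sum_{u\in G}\psi(u)=0$, the operator
$\sum_{u\in G}\cD_{1,x}(\{u\})\psi(u)$ is multiplication by $\lambda$. For
any unit vector $v$, it follows that
\[
\sum_{g,h\in G}c_{gh}\,\langle\psi(h)v,\psi(g)v\rangle=\lambda.
\]
Choose $\zeta\in\C$ with $|\zeta|=1$ and $\zeta\lambda=|\lambda|$. We apply
(F3) to the unit vectors $\psi(g)v$ and $\zeta\psi(h)v$, using the real part
of the inner product, and get
\[
|\lambda|\le2\max_{s_g,t_h\in\{\pm1\}}\sum_{g,h}c_{gh}\,s_gt_h.
\]
If $A=\{g:s_g=1\}$ and $B=\{h:t_h=1\}$, then the last sum equals
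$4\cE_x(A,B)$ by \eqref{eq:zerosum}. Lemma~\ref{lem:cut} now gives
$|\lambda|\le200\cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Let $x\ge n$.

\step{1}{sets containing the identity}
Let $1\in T\subset G$, and assume first that $K$ is totally complex. We
apply \eqref{eq:main} with $X:=\{1\}$, $H:=n$, and
$\kappa:=\lfloor x/n\rfloor$. Here $\mu\le2\mu_X$ and $\mu_Y\le\mu_X/n$, and
the sum over $Y$ is at least $-25n\cL$ by Lemma~\ref{lem:cut}. Since
$(\log n)/n\le1$, we get
\[
\cD_{n,\kappa n}(T)\le25\cL+2(2\cL-9)=29\cL-18.
\]
The primes in $(\kappa n,x]$ contribute at most $\log2+4<5$, so
$\cD_{n,x}(T)\le29\cL-13$.

For general $K$, let $K':=K(i)$, so that $n\le n'\le2n$ and
$\cL'\le\cL+1$. The primes in $(n,n']$ contribute at most $5$, and a prime
$p>n'$ is unramified in $K'$ if and only if it is unramified in $K$. When
$x\ge n'$, we apply the preceding bound to the preimage of $T$ in $G'$. In
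all cases,
\[
\cD_{n,x}(T)\le29(\cL+1)-13+5\le31\cL.
\]

\step{2}{the identity}
The character of the regular representation gives
\[
\nu_p(\{1\})-\frac1n=\frac1n\sum_{\chi\ne1}\chi(1)\chi(\Frob_p),
\]
where $\chi$ runs over the nontrivial irreducible characters of $G$. As
$\sum_{\chi\ne1}\chi(1)^2<n$, Theorem~\ref{thm:char} shows that
$|\cD_{1,y}(\{1\})|\le200\cL$ for all $y\ge1$. Therefore
$|\cD_{n,x}(\{1\})|\le400\cL$.

\step{3}{conclusion}
Applying Step~1 to $B\cup\{1\}$ and using Step~2, we see that
$\cD_{n,x}(B)\le431\cL$ for every $B\subset G$. Taking complements, we get
$|\cD_{n,x}(B)|\le431\cL$. If $S$ is a union of conjugacy classes, then
$\nu_p(S)$ is one when $\Frob_p\subset S$ and zero otherwise. By
\eqref{eq:mertens}, the difference in the statement of the theorem is
therefore within $4+\log\rho\le\cL$ of $\cD_{n,x}(S)$. This completes the
proof.
\end{proof}

\begin{remark}[Effectivity]
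Every constant above is effective, and we have not tried to optimize the
numbers $200$ and $500$. The proofs of the three theorems use no
$L$-functions. The only estimates for primes that enter are those of
Chebyshev and Mertens.
\end{remark}

\begin{remark}[Where the parameters enter]
\leavevmode
\begin{enumerate}
\item The root discriminant enters through the shortest vector of the
inverse different in Proposition~\ref{prop:zero}, and through the ramified
primes in \eqref{eq:mertens}.
\item The geometric mean in Proposition~\ref{prop:zero} produces the factor
$|T|/n$ in \eqref{eq:raw}. This is the source of the Chebotarev density.
\item The threshold $n$ in Theorems~\ref{thm:least} and~\ref{thm:sets}
comes from the choice $X=\{1\}$. A single variable must then carry as much
degree as all of the others together, which requires $H\gg n$, and that
variable detects only the primes $p>H$.
\item The class field tower removes the last term of \eqref{eq:M}. It can
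do so because no other term of that inequality depends on the degree.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alp}
L.~Alp\"oge,
Announcement of a proof of the Riemann hypothesis for Dirichlet
$L$-functions, with a Lean formalization. November 20, 2026.

\bibitem{Bnz}
W.~Banaszczyk,
New bounds in some transference theorems in the geometry of numbers.
\emph{Math. Ann.} 296 (1993), 625--635.

\bibitem{Ban1}
W.~D.~Banks,
On the OpenAI proof that Landau--Siegel zeros do not exist.
Preprint, arXiv:2610.15483, 2026.

\bibitem{Ban2}
W.~D.~Banks,
Landau--Siegel zeros over a base field and effective Brauer--Siegel.
Preprint, arXiv:2610.31402, 2026.

\bibitem{Ban3}
W.~D.~Banks,
The Alp\"oge--Claude proof of the Riemann hypothesis.
Preprint, arXiv:2612.09198, 2026.

\bibitem{CZ}
D.~Conlon and Y.~Zhao,
Quasirandom Cayley graphs.
\emph{Discrete Anal.} (2017), Paper No.~6.

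\bibitem{Fon}
J.-M.~Fontaine,
Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$.
\emph{Invent. Math.} 81 (1985), 515--538.

\bibitem{Ker}
B.~Kerr,
A simpler proof that there are no Landau--Siegel zeros.
Preprint, arXiv:2610.21099, 2026.

\bibitem{Kri}
J.-L.~Krivine,
Constantes de Grothendieck et fonctions de type positif sur les sph\`eres.
\emph{Adv. Math.} 31 (1979), 16--30.

\bibitem{LMO}
J.~C.~Lagarias, H.~L.~Montgomery, and A.~M.~Odlyzko,
A bound for the least prime ideal in the Chebotarev density theorem.
\emph{Invent. Math.} 54 (1979), 271--296.

\bibitem{LO}
J.~C.~Lagarias and A.~M.~Odlyzko,
Effective versions of the Chebotarev density theorem.
In \emph{Algebraic number fields}, Academic Press, London, 1977, 409--464.

\bibitem{Liu}
B.~Liu,
An alternative proof of the extended Riemann hypothesis for Dedekind zeta
functions. Preprint, arXiv:2612.21460, 2026.

\bibitem{MMS}
M.~R.~Murty, V.~K.~Murty, and N.~Saradha,
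Modular forms and the Chebotarev density theorem.
\emph{Amer. J. Math.} 110 (1988), 253--281.

\bibitem{OAI}
OpenAI,
Uniform exclusion of Landau--Siegel zeros.
Preprint, October 1, 2026.

\bibitem{PR}
C.~Peikert and A.~Rosen,
Lattices that admit logarithmic worst-case to average-case connection
factors. In \emph{Proc. 39th ACM Symposium on Theory of Computing}, 2007,
478--487.

\bibitem{Roq}
P.~Roquette,
On class field towers. In \emph{Algebraic number theory}
(J.~W.~S.~Cassels and A.~Fr\"ohlich, eds.), Academic Press, London, 1967,
231--249.

\bibitem{RS}
J.~B.~Rosser and L.~Schoenfeld,
Approximate formulas for some functions of prime numbers.
\emph{Illinois J. Math.} 6 (1962), 64--94.

\bibitem{Ser}
J.-P.~Serre,
Quelques applications du th\'eor\`eme de densit\'e de Chebotarev.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 54 (1981), 123--201.

\end{thebibliography}
\end{document}
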